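\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\rhobar}{\overline\rho}
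\newcommand{\wG}{\widehat G}
\newcommand{\wT}{\widehat T}
\newcommand{\wN}{\widehat N}
\newcommand{\wg}{\widehat{\mathfrak g}}
\newcommand{\wt}{\widehat{\mathfrak t}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title[Singularities of local Galois deformation rings]{On singularities of local Galois deformation rings\\ and the categorical mod $p$ Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a localised form of the categorical mod $p$ local Langlands correspondence for groups of arbitrary rank and $p$-adic fields $F$ of arbitrary degree. After a discriminant is inverted in cohomology, coherent sheaves on the stack of Galois representations with a given semisimplification become equivalent to a block of smooth representations of the groups $G_b(F)$, $b\in B(G)$. This holds for every split $G$ if $\zeta_p\in F$ and $p$ is prime to the order of the Weyl group, and for a range of general linear groups over every $F$ with $p$ odd. For $\GL_{p-1}(\Qp)$ it describes all coherent sheaves on these stacks modulo those with nilpotent support.
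\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, let $F/\Qp$ be an extension of finite degree $d$ with absolute Galois group $\Gamma_F$, and let $k=\overline{\mathbb F}_p$. Let $G$ be a split connected reductive group over $F$ which is not a torus. We fix a split maximal torus $T$, with roots $\Phi$ and Weyl group $W$, and write $\wG$ for the dual group over $k$ and $\wg$ for its Lie algebra.

To a continuous semisimple $\rhobar:\Gamma_F\to\wG(k)$, Pa\v{s}k\=unas and Quast \cite{PQ} attach an affine scheme $X^{\mathrm{gen}}_{\wG,\rhobar}$ with an action of $\wG$, whose completed local rings are Galois deformation rings. They prove that it is a local complete intersection. We write $X_{\rhobar}$ for its special fibre over $k$, and $Y_{\rhobar}\subset X_{\rhobar}$ for the closed subset whose $k$-points are the representations with semisimplification $\rhobar$. Let $\Coh(\fX_{\rhobar})$ be the derived category of bounded complexes of $\wG$-equivariant coherent sheaves on $X_{\rhobar}$ with cohomology supported on $Y_{\rhobar}$.

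These categories are local pieces of the Galois side of the categorical $p$-adic Langlands correspondence. Emerton, Gee and Hellmann \cite[Conjecture 6.1.14]{EGH} predict that the derived category of finitely presented smooth representations of $\GL_n(F)$ embeds into coherent sheaves on the Emerton--Gee stack. Following Fargues--Scholze \cite{FS}, one hopes that the groups $G_b(F)$, for $b$ in the Kottwitz set $B(G)$, together account for all coherent sheaves. For $\GL_2(\Qp)$ and $p\ge5$ the embedding has been constructed block by block by Johansson, Newton and Wang-Erickson \cite{JNWE}, and over the whole stack by Dotto, Emerton and Gee \cite{DEG}; see \cite{Do} for $p=3$. As far as we know, the literature contains no such theorem in higher semisimple rank, or for a non-abelian group over $F\neq\Qp$.

We show that the expected equivalence exists in these cases once both sides are localised along their cohomological operators. On the Galois side the operators come from the complete intersection property. An object of $\Coh(\fX_{\rhobar})$ has a support variety at $\rhobar$, which is a cone in
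\[H^2(\Gamma_F,\wg)^*=H^0(\Gamma_F,\wg^*(1))\subset\wg^*.\]
We call the object \emph{irregular} if this cone contains no regular semisimple element. We let $\Coh(\fX_{\rhobar})^{\reg}$ be the idempotent completion of the quotient by the irregular objects.

On the automorphic side the operators come from $p$-torsion in $G_b(F)$. If $E\subset G_b(F)$ is a finite elementary abelian $p$-group, then the product of the Chern classes of the roots is a class $\Delta_E\in H^{2|\Phi|}(E,\Fp)$. We call a bounded complex $\pi$ of smooth $k$-representations \emph{irregular} if $H^*(E,\pi)[\Delta_E^{-1}]=0$ for all $E$. We let $D(G_b(F))^{\reg}$ be the idempotent complete category generated, modulo irregular complexes, by the compact inductions of finite dimensional representations of compact open subgroups.

Let $F'=F(\zeta_p)$ and $e=[F':F]$. Throughout the paper we assume one of the following:
\begin{itemize}
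\item[(A)] $e=1$ and $p\nmid|W|$;
\item[(B)] $e>1$ and $G=\GL_n$, where $n=em+\varepsilon$ with $1\le m<p$ and $\varepsilon\in\{0,1\}$.
\end{itemize}
In case (A) let $S=T$ and $\Omega=W$. In case (B) let $S$ be the torus with $S(F)=(F'^\times)^m\times(F^\times)^\varepsilon$ and let $\Omega=\Gal(F'/F)\wr S_m$. A smooth character $\chi:S(F)\to k^\times$ gives a semisimple representation $\rho_\chi:\Gamma_F\to\wG(k)$, by class field theory and, in case (B), induction from $F'$. It also gives a block $D(G_b(F))^{\reg}_\chi$. Its objects are those whose restriction to the normaliser of each copy of $S$ in $G_b$ is built, modulo irregular complexes, from representations induced from $\Omega$-conjugates of $\chi$ (Definition \ref{def_block}). Let $S_p$ be the pro-$p$ completion of $S(F)$ and let $\Lambda=k\br{S_p}$, the deformation ring of $\chi$.

\begin{thm}[Proposition \ref{parameters}, Theorem \ref{main}, Proposition \ref{eis}]\label{intro_main}
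If $\rhobar$ is not conjugate to any $\rho_\chi$ then $\Coh(\fX_{\rhobar})^{\reg}=0$. If $\rhobar=\rho_\chi$ then $\chi$ is unique up to $\Omega$, and there is an equivalence of triangulated categories
\[\mathfrak A_\chi:\bigoplus_{b\in B(G)}D(G_b(F))^{\reg}_\chi\xrightarrow{\ \sim\ }\Coh(\fX_{\rhobar})^{\reg}\]
with the following properties:
\begin{enumerate}
\item the centre of $\wG$ acts on the image of the summand $b$ through the Kottwitz invariant $\kappa(b)$;
\item the pseudodeformation ring $R^{\ps}$ of $\rhobar$ acts on the source through the map $R^{\ps}\to\Lambda$ given by the universal deformation of $\chi$;
\item in case {\rm(A)}, if $\chi\circ\alpha^\vee\neq1$ for all $\alpha\in\Phi$, then $\mathfrak A_\chi$ takes parabolic induction from $T(F)$ to the normalised Eisenstein functor.
\end{enumerate}
\end{thm}

Case (A) contains every root system, and every $F$ satisfies $e=1$ after a tame extension of degree at most $p-1$. Case (B) applies to $\Qp$ itself.

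\subsection{Irreducible parameters}
The localisation loses least when $G=\GL_n$ and $n=e>1$, for example for $\GL_{p-1}$ over an unramified field. Here it is the passage to the stable category.

\begin{cor}[Corollary \ref{stable}]\label{intro_stable}
Let $n=e>1$, let $\chi$ be a smooth character of $F'^\times$ and let $\rhobar=\Ind_{\Gamma_{F'}}^{\Gamma_F}\chi$. For $i\in\ZZ$ let $b_i\in B(\GL_n)$ be basic with $\kappa(b_i)=i$. Up to idempotent completion, the following categories are equivalent:
\begin{enumerate}
\item the objects of central weight $i$ in $\Coh(\fX_{\rhobar})$, modulo those with nilpotent support variety;
\item the $\chi$-block of smooth representations of the inner form $G_{b_i}(F)$ of $\GL_n(F)$, modulo the complexes with vanishing Tate cohomology for every subgroup of order $p$.
\end{enumerate}
\end{cor}

For $\chi$ in general position $\rhobar$ is irreducible. Correspondingly, every representation induced from a proper parabolic subgroup is zero in (2).

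\subsection{What is not proved}
Theorem \ref{intro_main} falls short of the conjecture of \cite{EGH}. The localisation kills perfect complexes on one side, and representations compactly induced from torsion-free open subgroups on the other. It gives no information when the groups $G_b(F)$ have no $p$-torsion. We work modulo $p$, and with one $\rhobar$ at a time as in \cite{JNWE}, not over the whole Emerton--Gee stack. Our equivalence depends on choices, and we do not compare it with Taylor--Wiles patching.

\subsection{Sketch of the proof}
We reduce each side to the torus $S$. In this respect the argument resembles the generic geometric Langlands correspondence of Bezrukavnikov--Braverman \cite{BB}, although our discriminant lies in positive cohomological degree.

On the automorphic side we show that restriction to the normalisers of the copies of $S$ is an equivalence on all of $D(G_b(F))^{\reg}$ (Theorem \ref{restriction}). This is a localisation theorem in the tradition of Quillen \cite{Qu} and Henn \cite{He}. The use of Tate cohomology to realise Langlands functoriality is due to Treumann--Venkatesh \cite{TV}. A different stable category, that of pro-$p$ Iwahori--Hecke modules in semisimple rank one, is studied by Dupr\'e \cite{Du}.

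On the Galois side our supports are an instance of the singular supports of Arinkin--Gaitsgory \cite{AG}. By \cite{PQ} the equations of the deformation space form a regular sequence. A theorem of Orlov and Isik, which we need for groups that are not linearly reductive, then replaces coherent sheaves by the singularity category of one function $\cW(\rho,\xi)$, the pairing of $\xi\in H^2(\Gamma_F,\wg)^*$ with the Demushkin relation. The key point is that for regular $\xi$ local Tate duality makes $\cW$ a non-degenerate quadratic form in the directions transverse to the torus. Kn\"orrer periodicity \cite{Kn} removes these directions. The answer could be twisted by a Clifford algebra, and by a $2$-cocycle on each side. We show that all three twists are trivial.

\subsection{Overview by section}
Section \ref{sec_tori} contains the group theory. Section \ref{sec_smooth} treats smooth representations. Section \ref{sec_sg} proves the facts on equivariant singularity categories that we need. In Section \ref{sec_eq} we write down equations for $X_{\rhobar}$, and in Section \ref{sec_normal} we bring them to a normal form. Section \ref{sec_main} compares the two sides.

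\subsection{Notation}
We fix $\zeta_p$ and write $\omega$ for the mod $p$ cyclotomic character. Let $\varphi:\Gal(F'/F)\to W$ be trivial in case (A), and the permutation action with $m$ free orbits and $\varepsilon$ fixed points in case (B). Then $S$ is the twist of $T$ by $\varphi$, and $\Omega$ is the centraliser of $\varphi$ in $W$. In both cases $p\nmid|\Omega|$. We let $\Xi$ be the group of $\varphi$-coinvariants of $X_*(T)$. Stabilisers in $\Omega$ are indicated by subscripts. We write $\cC^\natural$ for the idempotent completion of a triangulated category $\cC$, and $C(Z)$, $C_c(Z)$ for the locally constant, respectively locally constant and compactly supported, $k$-valued functions on $Z$.

\section{Cyclotomic tori}\label{sec_tori}

In this section we classify the copies of $S$ in the groups $G_b$ (Proposition \ref{tori}) and the parameters with a regular obstruction (Proposition \ref{parameters}). The statements about extending characters are what makes the two $2$-cocycles vanish.

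\begin{lem}\label{free}
An element $w\in W$ which fixes a vector of $X_*(T)\otimes k$ on which no root vanishes is trivial.
\end{lem}
\begin{proof}
This is clear for $\GL_n$. In case (A) the order of $w$ is prime to $p$, so its fixed space in $X_*(T)\otimes k$ is spanned by the image of $X_*(T)^w$. If $w\ne1$ then some root vanishes on $X_*(T)^w$.
\end{proof}

\subsection{The automorphic side}
Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. For $b\in G(\breve F)$ we have $G_b(F)=\{g\in G(\breve F):b\sigma(g)b^{-1}=g\}$, and $G_b$ is an inner form of a Levi subgroup of $G$, see \cite{Ko}.

We call a finite elementary abelian $p$-subgroup $E\subset G_b(F)$ \emph{elementary}. Over an algebraic closure $E$ lies in a maximal torus of $G_b$. This is clear for $\GL_n$; in case (A) it holds because a finite $p$-group normalises a maximal torus \cite{BoS} and $p\nmid|W|$. The roots of $G$ for this torus give homomorphisms $\alpha:E\to\mu_p=\Fp$. With $\beta$ the Bockstein, we put
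\[\Delta_E=\prod_{\alpha\in\Phi}\beta(\alpha)\in H^{2|\Phi|}(E,\Fp).\]
This class depends only on the adjoint action of $E$, so it is compatible with conjugation and with restriction to subgroups. We say that $E$ is \emph{regular} if no root is trivial on $E$; otherwise $\Delta_E=0$. A regular $E$ lies in a unique maximal torus, the neutral component of its centraliser, and this is an $F$-torus of $G_b$. We call the tori obtained in this way \emph{cyclotomic}.

\begin{prop}\label{tori}
The pairs consisting of $b\in B(G)$ and a $G_b(F)$-conjugacy class of cyclotomic tori in $G_b$ are in bijection with $\Xi/\Omega$. If such a pair corresponds to $\lambda\in\Xi$, then the following hold:
\begin{enumerate}
\item $\kappa(b)$ is the image of $\lambda$ in $X^*(Z(\wG))$;
\item the torus is isomorphic to $S$, and its normaliser $N_\lambda$ in $G_b(F)$ is an extension of $\Omega_\lambda$ by $S(F)$;
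\item every smooth character $S(F)\to k^\times$ extends to its stabiliser in $N_\lambda$.
\end{enumerate}
Each $b$ occurs in finitely many pairs.
\end{prop}
\begin{proof}
\emph{Case} (A). Let $S'\subset G_b$ be the torus containing a regular $E$. The group $\Gamma_F$ acts on $X_*(S')$ through $W$ and fixes $E\subset X_*(S')\otimes\mu_p$ pointwise. As $\mu_p\subset F$, Lemma \ref{free} shows that $S'$ is split, so $G_b$ is split. Represent $b$ by a basic element of the Levi subgroup $M$ of which $G_b$ is an inner form. Its class in $H^1(F,M_{\mathrm{ad}})=\pi_1(M_{\mathrm{ad}})$ is trivial. Hence its Kottwitz invariant for $M$ comes from a central cocharacter $\lambda$ of $M$, and $b$ is the class of $\lambda(\varpi)$, where $\varpi$ is a uniformiser of $F$.

Conversely, let $\lambda\in X_*(T)$. The class of $b=\lambda(\varpi)$ determines, and is determined by, the $W$-orbit of $\lambda$, and $G_b$ is the centraliser $M$ of $\lambda$. Its split maximal tori are conjugate, and they are cyclotomic since $T(F)[p]$ is regular. This proves everything except (3).

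Let $k_F$ be the residue field. The Teichm\"uller lifts and the Tits lifts of $W_\lambda$ generate a subgroup $N_0\cong N_M(T)(k_F)$, of order prime to $p$, and
\[N_\lambda=\bigl(\varpi^{X_*(T)}\times T(1+\varpi\mathcal O_F)\bigr)\rtimes N_0.\]
So it suffices to extend a character of $T(k_F)$ to its stabiliser in $N_0$. This is a case of the theorem of Lusztig and Geck that a cuspidal character of a Levi subgroup of a finite reductive group extends to its stabiliser in the normaliser of the Levi, \cite[Theorem 8.6]{Lu}, \cite{Ge}.

\emph{Case} (B). View $b$ as an isocrystal $\mathcal V$ of rank $n$. Then $E$ is regular if and only if it acts on $\mathcal V$ through $n$ distinct characters over an algebraic closure. In that case the image of $F[E]$ in the endomorphisms of $\mathcal V$ is an \'etale algebra of degree $n$, over which $\mathcal V$ has rank one. Since $F[E]$ is the product of $F$ with copies of $F'$, this image is isomorphic to $F'^m\times F^\varepsilon$. Conversely, the $p$-torsion in the units of such a subalgebra is regular.

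Rank one isocrystals over $F'^m\times F^\varepsilon$ are classified by their degree in $\ZZ^{m+\varepsilon}=\Xi$ and have automorphism group $S(F)$, and $\Omega$ is the automorphism group of the algebra. This gives the bijection, (1) and (2). The slopes of $\mathcal V$ determine $\lambda$ up to finitely many choices.

Decomposing $\mathcal V$ according to the factors of the algebra, we see that $N_\lambda$ is a product of $(F^\times)^\varepsilon$ and of groups $\mathcal N\wr S_j$, where $\mathcal N$ is an extension of $\Gal(F'/F)$ by $F'^\times$. After conjugating $\chi$ in $N_\lambda$, its stabiliser is a product of $(F^\times)^\varepsilon$ and of groups $\mathcal N_\theta\wr S_j$. Here $\chi$ restricts to $\theta^{\boxtimes j}$ and $\mathcal N_\theta$ is the stabiliser of $\theta$ in $\mathcal N$. Since $\mathcal N_\theta/F'^\times$ is cyclic, $\theta$ extends to $\mathcal N_\theta$, and so $\theta^{\boxtimes j}$ extends to the wreath product.
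\end{proof}

\subsection{The Galois side}\label{dual}
Let $\wT\subset\wG$ be the dual torus and write $\wg=\wt\oplus\fr$, where $\fr$ is the sum of the root spaces. We view $\wt^*=X_*(T)\otimes k$ as the linear forms vanishing on $\fr$.

There is a non-degenerate invariant form on $\wg$, and an equivariant morphism
\[\ell:\wG\to\wg\quad\text{with}\quad\ell(1)=0,\quad d_1\ell=\mathrm{id}.\]
For $\GL_n$ take the trace form and $g\mapsto g-1$. In case (A) we follow \cite[Section 9.3]{BR}. The map $\wG\to\wG_{\mathrm{ad}}\times\wG_{\mathrm{ab}}$ is \'etale. Each simple factor of $\wG_{\mathrm{ad}}$ has a representation with non-degenerate trace form: the standard one in type $B$, the endomorphisms of the standard one in types $A$, $C$, $D$, and the adjoint one otherwise. One projects $g-1$ orthogonally to the Lie algebra.

An element of $\wg^*$ is \emph{regular} if it is conjugate to an element of $\wt^*$ on which no $\alpha\in\Phi$ vanishes. By Lemma \ref{free} its stabiliser in $\wG(k)$ is a maximal torus. The regular locus is isomorphic to $\wG\times^{N_{\wG}(\wT)}\wt^{*,\reg}$. It is the non-vanishing locus of the invariant polynomial $\Delta$ which restricts to $\prod_{\alpha\in\Phi}\alpha$ on $\wt^*$. For a representation $\rhobar$ we put
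\[V=H^0(\Gamma_F,\wg^*(1))=\{\xi\in\wg^*:\xi\circ\Ad\rhobar(\gamma)=\omega(\gamma)\xi\text{ for all }\gamma\in\Gamma_F\}.\]
We realise $\rho_\chi$ as a homomorphism to $N_{\wG}(\wT)$ lifting $\varphi$. Its image $C$ is finite of order prime to $p$. For $\rhobar=\rho_\chi$ we let
\[H=Z_{\wG}(C),\qquad\wN=H\cap N_{\wG}(\wT),\qquad\fa=V\cap\wt^*.\]
The groups $H$ and $\wN$ are smooth. The space $\fa=(X_*(T)\otimes k(1))^{\Gamma_F}$ contains regular elements.

\begin{prop}\label{parameters}
The space $V$ contains a regular element if and only if $\rhobar$ is conjugate to some $\rho_\chi$. For $\rhobar=\rho_\chi$ the following hold:
\begin{enumerate}
\item $V^{\reg}=H\times^{\wN}\fa^{\reg}$;
\item $\rho_{\chi'}$ is conjugate to $\rho_\chi$ if and only if $\chi'\in\Omega\chi$;
\item $\wN$ is an extension of $\Omega_\chi$ by the torus $\wT^\varphi$ with character group $\Xi$, and every $\lambda\in\Xi$ extends to its stabiliser in $\wN$.
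\end{enumerate}
\end{prop}
\begin{proof}
Conjugate a regular $\xi\in V$ into $\wt^*$. The image of $\rhobar$ scales $\xi$, so it normalises $\wT$. In case (A) it fixes $\xi$, so it lies in $\wT$. In case (B) it permutes the $n$ distinct coordinates of $\xi$ as multiplication by $\mu_e$ does. The orbits are free, apart from a possible coordinate $0$. In both cases $\rhobar$ is conjugate to some $\rho_\chi$.

Sending $\xi$ to its stabiliser gives an $H$-equivariant map $V^{\reg}\to(\wG/N_{\wG}(\wT))^C$, whose fibre over $\wT$ is $\fa^{\reg}$. As $p\nmid|C|$, the target is smooth and the orbit maps of $H$ are surjective on tangent spaces, so the orbits are open and closed. Since $V^{\reg}$ is connected it maps to the orbit $H/\wN$, which is (1).

If $\rho_{\chi'}$ and $\rho_\chi$ are conjugate, then by (1) they are conjugate by an element of $N_{\wG}(\wT)$, whose image in $W$ centralises $\varphi$. The $\wT$-conjugacy class of $\rho_\chi$ determines $\chi$. This gives (2) and the first half of (3). In case (A), $\lambda$ extends to the Levi subgroup of $\wG$ with Weyl group $W_\lambda$, which contains the stabiliser of $\lambda$ in $\wN$. In case (B) the stabiliser is a product of $\Gm^\varepsilon$ and of groups $\mathcal N\wr S_j$, with $\mathcal N$ an extension of a cyclic group by $\Gm$, and we argue as in Proposition \ref{tori}.
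\end{proof}

\section{Smooth representations}\label{sec_smooth}

The main result of this section is Theorem \ref{restriction}. Corollary \ref{aut_blocks} deduces the structure of the blocks. We will compute in quotient categories using the following lemma.

\begin{lem}\label{colim}
Let $\mathcal N$ be a thick subcategory of a triangulated category $\mathcal D$. Let $\cdots\to X_1\to X_0=X$ be morphisms with cones in $\mathcal N$, such that every morphism from some $X_j$ to an object of $\mathcal N$ vanishes on $X_{j'}$ for $j'\gg j$. Then $\Hom_{\mathcal D/\mathcal N}(X,Y)=\varinjlim_j\Hom_{\mathcal D}(X_j,Y)$ for all $Y$.
\end{lem}
\begin{proof}
If $s:X'\to X$ has cone in $\mathcal N$, then $X_j\to X$ factors through $s$ for large $j$. This gives surjectivity. A morphism which vanishes in the quotient factors through an object of $\mathcal N$, which gives injectivity.
\end{proof}

\subsection{Irregular complexes}
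Let $\cG$ be a closed subgroup of $G_b(F)$, and let $D^b(\cG)$ be the bounded derived category of all its smooth $k$-representations. We call $\pi\in D^b(\cG)$ \emph{irregular} if $H^*(E,\pi)[\Delta_E^{-1}]=0$ for all elementary $E\subset\cG$. Only regular $E$ matter here. We write $\Hom^{\reg}$ for morphisms in the idempotent completion of $D^b(\cG)/(\text{irregular complexes})$. We let $D(\cG)^{\reg}$ be the thick subcategory of this completion generated by the $\cInd_K^{\cG}\tau$, with $K$ compact open and $\tau$ finite dimensional.

Let $K\subset G_b(F)$ be compact. By \cite[Section 13]{Qu}, $K$ has finitely many conjugacy classes of elementary subgroups. Moreover, the kernel of $H^*(K,\Fp)\to\varprojlim_EH^*(E,\Fp)$ is nilpotent, and every element of the target has a $p$-power in the image. So there is a class $\Delta_K$ of positive even degree which restricts to the same power of $\Delta_E$ on every $E$, and any two such classes have a common power. We put
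\[H_\Delta^*(K,\pi)=H^*(K,\pi)[\Delta_K^{-1}].\]
This functor commutes with filtered colimits of uniformly bounded complexes and satisfies Shapiro's lemma.

\begin{lem}\label{stalk}
Let $K$ act continuously on a locally profinite set $Z$, and let $\pi$ be the compactly supported sections of a bounded complex of equivariant sheaves on $Z$, with stalks $\pi_z$. If $H^*_\Delta(K_z,\pi_z)=0$ for all $z\in Z$, then $H^*_\Delta(K,\pi)=0$.
\end{lem}
\begin{proof}
The group $H^*_\Delta(K,\pi)$ is a non-degenerate $C_c(Z/K)$-module, so it vanishes if its stalks do. Its stalk at the orbit of $z$ is $H^*_\Delta(K,\Ind_{K_z}^K\pi_z)=H^*_\Delta(K_z,\pi_z)$.
\end{proof}

\begin{lem}\label{detect}
If $\pi\in D^b(K)$ is irregular, then $H^*_\Delta(K,M\otimes\pi)=0$ for every smooth representation $M$ of $K$.
\end{lem}
\begin{proof}
If $K$ is elementary this holds because $M$ is a union of iterated extensions of $k$. If $K$ is finite it then follows from Carlson's theorem \cite[Theorem 2.1]{Ca}: the trivial module is a summand of an iterated extension of modules induced from elementary subgroups.

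In general we use Serre's tensor induction argument. Let $U$ be a torsion-free open normal pro-$p$ subgroup of $K$. It has finite cohomological dimension, so $k$ has a finite resolution $I^\bullet$ by direct sums of copies of $C(U)$. The tensor induction $J^\bullet=\bigotimes_{K/U}I^\bullet$ is a finite resolution of $k$ by smooth representations of $K$. Its terms are equivariant modules over $\bigotimes_{K/U}C(U)=C(Z)$, where $Z\cong U^{[K:U]}$. Since $U$ acts freely on $Z$, the stabilisers $K_z$ are finite. Lemma \ref{stalk} and the finite case give $H^*_\Delta(K,J^a\otimes M\otimes\pi)=0$ for every $a$, and the assertion follows.
\end{proof}

\begin{lem}\label{hom_reg}
For $K\subset\cG$ compact open, $\tau$ finite dimensional and $\pi\in D^b(\cG)$ we have $\Hom^{\reg}(\cInd_K^{\cG}\tau,\pi[i])=H^i_\Delta(K,\tau^*\otimes\pi)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{colim} to $X_j=\cInd_K^{\cG}\tau[-j\deg\Delta_K]$, with transition maps induced by $\Delta_K$. Their cones are irregular by the Mackey formula. The second hypothesis is Lemma \ref{detect}.
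\end{proof}

\subsection{Restriction to normalisers}
Let $N_1,\dots,N_s$ be the normalisers in $G_b(F)$ of representatives of the conjugacy classes of cyclotomic tori. Since $p\nmid|\Omega|$, an elementary subgroup which normalises a cyclotomic torus lies in that torus.

\begin{thm}\label{restriction}
Restriction induces an equivalence
\[D(G_b(F))^{\reg}\xrightarrow{\ \sim\ }\prod_{j=1}^sD(N_j)^{\reg}.\]
A complex $\pi\in D^b(G_b(F))$ lies in $D(G_b(F))^{\reg}$ as soon as its restrictions lie in the $D(N_j)^{\reg}$.
\end{thm}
\begin{proof}
Every regular subgroup is conjugate into some $N_j$, so restriction preserves and detects irregularity. Let $X=\cInd_K^{G_b(F)}\tau$. Let $\Sigma$ be the set of cyclotomic tori which contain a regular subgroup of $K$. It is a finite union of $K$-orbits, hence a profinite $K$-set.

By the Mackey formula, the restrictions of $X$ to the $N_j$ are direct sums, indexed together by the $K$-orbits of cyclotomic tori $S'$. Up to conjugation, the summand for $S'$ is compactly induced from the stabiliser of $S'$ in $K$. If $S'\notin\Sigma$ then this stabiliser has no regular subgroup, and the sum of all such summands is irregular. Thus $X|_{N_j}$ lies in $D(N_j)^{\reg}$. Lemma \ref{hom_reg} and Shapiro's lemma identify the restriction map
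\begin{equation}\label{res_hom}
\Hom^{\reg}(X,\pi)\to\prod_j\Hom^{\reg}(X|_{N_j},\pi|_{N_j})
\end{equation}
with the map $H^0_\Delta(K,\tau^*\otimes\pi)\to H^0_\Delta(K,C(\Sigma)\otimes\tau^*\otimes\pi)$ induced by $k\to C(\Sigma)$.

We claim that the cone of $k\to C(\Sigma)$ is irregular. Let $E\subset K$ be regular and let $S'\in\Sigma$ be its torus. Evaluation at $S'$ identifies the cone, as a representation of $E$, with $C_c(\Sigma\setminus\{S'\})$. The stabiliser in $E$ of a torus $S''\ne S'$ lies in both $S'$ and $S''$, so it is not regular. The claim follows from Lemma \ref{stalk}. By Lemma \ref{detect}, \eqref{res_hom} is bijective for every $\pi$. It is then bijective for every $X\in D(G_b(F))^{\reg}$, and the functor is fully faithful.

Let $\tau$ be a finite dimensional representation of a compact open $U\subset N_j$. Choose a compact open $K_1\subset G_b(F)$ normalised by $U$ with $K_1\cap N_j\subset\ker\tau$, and extend $\tau$ to $K=UK_1$. Then $\cInd_U^{N_j}\tau$ is a summand of the restriction of $\cInd_K^{G_b(F)}\tau$. The source being idempotent complete, the functor is essentially surjective.

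For the last assertion choose $X\in D(G_b(F))^{\reg}$ with the same restrictions as $\pi$. By \eqref{res_hom} these isomorphisms come from a map $X\to\pi$, whose cone is irregular.
\end{proof}

\subsection{Blocks}\label{sec_blocks}
Let $E_S=S(F)[p]=S_p[p]$. Restriction $\Ext^1_{\Zp}(S_p,\Fp)\to\Ext^1_{\Zp}(E_S,\Fp)$ is bijective. So each $\beta(\alpha)\in H^2(E_S,\Fp)$ extends uniquely to the class of an abelian extension of $S_p$. Let $\Delta_S\in H^{2|\Phi|}(S_p,\Fp)$ be the product of these classes. It is $\Omega$-invariant.

We call a bounded complex $M$ of finite length $\Lambda$-modules \emph{irregular} if $H^*(S_p,M)[\Delta_S^{-1}]=0$. Since $M$ is built from $k$, this means that a power of $\Delta_S$ acts on $M$ by zero. For $\Omega'\subset\Omega$ let
\[\cT(\Omega')=\bigl(D^b(\text{finite length }\Lambda\rtimes\Omega'\text{-modules})/(\text{irregular complexes})\bigr)^\natural.\]
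This category is non-zero, as $\Delta_S$ is not nilpotent.

\begin{defi}\label{def_block}
The block $D(G_b(F))^{\reg}_\chi$ consists of the objects of $D(G_b(F))^{\reg}$ whose restriction to each $N_j$ lies in the thick subcategory of $D(N_j)^{\reg}$ generated by the $\Ind_{S(F)}^{N_j}\chi'$ with $\chi'\in\Omega\chi$.
\end{defi}

\begin{cor}\label{aut_blocks}
$\bigoplus_{b\in B(G)}D(G_b(F))^{\reg}_\chi\cong\bigoplus_{\lambda\in\Xi/\Omega_\chi}\cT(\Omega_{\chi,\lambda})$, where the summand $\lambda$ belongs to the $b$ attached to $\lambda$ in Proposition \ref{tori}.
\end{cor}
\begin{proof}
Let $N=N_\lambda$, and let $\mathcal A$ be the category of finite dimensional smooth representations of $N$ whose constituents under $S(F)$ are $N$-conjugate to $\chi$. Let $\widetilde\chi$ extend $\chi$ to its stabiliser $N_\chi$. The pushout of $N_\chi$ along $S(F)\to S_p$ is $S_p\rtimes\Omega_{\chi,\lambda}$, because $p\nmid|\Omega|$. Thus $M\mapsto\Ind_{N_\chi}^N(\widetilde\chi\otimes M)$ identifies finite length $\Lambda\rtimes\Omega_{\chi,\lambda}$-modules with $\mathcal A$.

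Write $S(F)=S_0\times\ZZ^a$ with $S_0$ compact. Distinct characters of $S(F)$ have no $\Ext$ groups between them, and $H^*(S_p,k)=H^*(S(F),k)$. It follows that $D^b(\mathcal A)\to D^b(N)$ is fully faithful, and that the images for non-conjugate characters are orthogonal. The Koszul resolution for $\ZZ^a$ shows that the image lies in the thick subcategory generated by compact inductions.

As $p\nmid|\Omega|$, the class $\Delta_S$ extends uniquely to $N$. By Lemma \ref{detect}, a power of it kills any morphism from an object of $D^b(\mathcal A)$ to an irregular complex. In particular the two notions of irregularity agree on $D^b(\mathcal A)$. Lemma \ref{colim}, applied in $D^b(\mathcal A)$ and in $D^b(N)$, shows that morphisms in both quotients are obtained by inverting $\Delta_S$. Hence $\Ind_{S(F)}^N\chi$ generates a copy of $\cT(\Omega_{\chi,\lambda})$ in $D(N)^{\reg}$.

By Theorem \ref{restriction} and Proposition \ref{tori}, the left hand side is the sum of these categories over the $\Omega$-orbits in $\Omega\chi\times\Xi$. These orbits are indexed by $\Xi/\Omega_\chi$.
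\end{proof}

\section{Singularity categories}\label{sec_sg}

In this section $H$ is any smooth affine algebraic group over $k$. Rings are noetherian $k$-algebras with a rational action of $H$. We write $D^H(B)$ for the bounded derived category of finitely generated equivariant $B$-modules, and $\Sg^H(B)$ for its quotient by the complexes which are perfect over $B$. For a stable ideal $I$ we let $\Sg^H_I(B)$ be the idempotent completion of the subcategory of complexes which are perfect outside $V(I)$.

Without a group action the results below are known: Proposition \ref{orlov} is due to Orlov and Isik, see \cite{Is} and \cite{BS}, and Lemma \ref{completion} is due to Orlov \cite{Or}. We adapt their arguments, since our $H$ need not be linearly reductive.

\subsection{The generic hypersurface}
Let $P$ be a regular ring of finite dimension and let $V\ne0$ be a finite dimensional representation of $H$. Let $f:V\to P$ be an equivariant linear map whose Koszul complex resolves $A=P/(f(V))$. Choose a basis $(e_i)$ of $V$, with coordinates $(\xi_i)$. For a $P$-module $M$ write $M[V]=M\otimes k[V]$, graded with the $\xi_i$ in weight $1$. Put
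\[\cW=\sum_if(e_i)\xi_i\in P[V],\qquad B=P[V]/(\cW).\]
The element $\cW$ is not a zero divisor. We regard the grading as an action of $\Gm$ and write $(j)$ for its shift.

\begin{prop}\label{orlov}
The functor $\Theta:D^H(A)\to\Sg^{H\times\Gm}(B)$, $M\mapsto M[V]$, is fully faithful, and $\Theta(M)(1)\cong\Theta(M)[2]$.
\end{prop}
\begin{proof}
Equivariant morphisms are computed by applying $R\Gamma(H\times\Gm,-)$ to $\RHom$, so in the first two steps we may forget $H$.

\emph{Step 1: $\RHom_A(M,M')\to\RHom_B(M[V],M'[V])_0$ is an isomorphism.} By adjunction we may take $M=A$, and we may take $M'$ to be a module. The Tate resolution \cite[Theorem 4]{Ta} of $A[V]$ over $B$ is obtained from the Koszul complex of $f$ by adjoining a divided power variable, of degree $2$ and weight $1$, which kills the cycle $\sum\xi_ie_i$. The complex of weight $0$ maps from it to $M'[V]$ is $M'\otimes\bigwedge V^*\otimes\Sym V^*$. As $f$ kills $M'$, its differential is the Koszul differential $\bigwedge^{a+1}V^*\otimes\Sym^jV^*\to\bigwedge^aV^*\otimes\Sym^{j+1}V^*$. So its cohomology is $M'$.

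\emph{Step 2.} Let $\mathcal P_-$ and $\mathcal P_+$ be generated by the complexes $Q\otimes^L_PB(-j)$, with $Q\in D^H(P)$ and with $j<0$, respectively $j\ge0$. There are no morphisms from $\mathcal P_-$ to $M'[V]$, since $M'[V]$ has no negative weights. Duality for the hypersurface $B$ gives
\[\RHom_B(M[V],B)\cong\RHom_P(M,P)[V](-1)[1],\]
which has weights $\ge1$. Hence there are no morphisms from $M[V]$ to $\mathcal P_+$.

\emph{Step 3: every perfect $Z$ sits in a triangle $Z_-\to Z\to Z_+$ with $Z_\pm\in\mathcal P_\pm$.} Let $j$ be the lowest weight in the cohomology of $Z$, and form the cone of $Z_j\otimes_P^LB(-j)\to Z$. This removes the lowest of the finitely many weights of $Z\otimes_B^LP$. We conclude by induction and the graded Nakayama lemma.

A map $Z\to M'[V]$ from a perfect complex therefore factors through $Z_+$. So a map $M[V]\to M'[V]$ which factors through $Z$ is zero, and $\Theta$ is faithful. A morphism in the quotient is represented by a map from $M[V]$ to the cone of some $Z\to M'[V]$, and we may replace $Z$ by $Z_+$. By Step 2 it then lifts to $M'[V]$, and $\Theta$ is full. The last assertion follows from the triangle $M[V](-1)[1]\to M\otimes_P^LB\to M[V]$.
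\end{proof}

\begin{remar}\label{fibre}
Let $y$ be a $k$-point of $\Spec A$ and let $0\ne\xi\in V$. The equations of the point $\xi$ form a regular sequence on $B$ and on the terms of $M[V]$. Hence $M[V]$ is perfect at $(y,\xi)$ if and only if $M_y$ is perfect over $P_y/(f(\xi))$.
\end{remar}

\subsection{Completion}
In this subsection we suppose that $H^0$ is a torus and $p\nmid|H/H^0|$, so that $H$ is linearly reductive. Then any ring $B$ is graded by $X^*(H^0)$. Let $B^\wedge$ be its graded $I$-adic completion, formed in each degree separately. The usual arguments show that $B^\wedge$ is flat over $B$, that $B^\wedge/I^nB^\wedge=B/I^n$, and that homogeneous ideals of $B^\wedge$ are finitely generated. The last property implies that $B^\wedge$ is noetherian \cite{GY}.

\begin{lem}\label{completion}
The category $\Sg_I^H(B)$ is generated, as a thick subcategory, by the $B/I$-modules. Base change $\Sg_I^H(B)\to\Sg_I^H(B^\wedge)$ is an equivalence.
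\end{lem}
\begin{proof}
Let $D_I(B)\subset D^H(B)$ consist of the complexes with $I$-power torsion cohomology. By flat base change for $\Ext$, the functor $D_I(B)\to D_I(B^\wedge)$ is an equivalence which matches the perfect objects. So it suffices to show that $D_I(B)$ modulo its perfect objects embeds into $\Sg^H_I(B)$, with dense image.

Let $x_1,\dots,x_r$ be a basis of a stable subspace generating $I$. The Koszul complex $\mathcal K_n$ on the $x_i^{p^n}$ is equivariant and perfect, and lies in $D_I(B)$. Let $Z\to M$ be a morphism with $Z$ perfect and $M\in D_I(B)$. Every morphism to $M$ is killed by a power of $I$. Extending over one $x_i$ at a time, we see that $Z\to M$ factors through $Z\to\mathcal K_n\otimes Z$ for large $n$. As invariants are exact, it factors equivariantly. This gives full faithfulness.

Let $M$ be perfect outside $V(I)$, and let $Q$ be an equivariant projective resolution of $M$. Morphisms to $M$ in the singularity category, with or without $H$, are the colimit over $j$ of the morphisms to the brutal truncations $Q^{\le-j}$. Hence the non-equivariant ones form a rational representation whose invariants are the equivariant ones. They commute with localisation, so they are $I$-power torsion. The previous argument now shows that the identity of $M$ factors through $\mathcal K_n\otimes M$.
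\end{proof}

\subsection{Inverting an invariant}
We return to the setting of Proposition \ref{orlov}. Let $\Delta\in k[V]^H$ be homogeneous of degree $\delta>0$. Suppose that its non-vanishing locus is $H\times^{H_1}V_1$, where $V_1$ is smooth, affine and $\Gm$-stable, $H_1^0$ is a torus and $p\nmid|H_1/H_1^0|$. Let $B_1=(P\otimes k[V_1])/(\cW)$, and let $\mm$ be the ideal of an $H$-fixed $k$-point of $\Spec A$.

\begin{prop}\label{localise}
Let $\cC\subset D^H(A)$ be a thick subcategory containing all the modules killed by $\mm$. Suppose that $M\otimes k[V_1]$ is perfect over $B_1$ outside $V(\mm)$ for all $M\in\cC$, and let $\cC_0$ consist of those $M$ for which it is perfect. Then $M\mapsto M\otimes k[V_1]$ induces an equivalence $(\cC/\cC_0)^\natural\cong\Sg_\mm^{H_1\times\Gm}(B_1)$.
\end{prop}
\begin{proof}
Equivariant modules over $B[1/\Delta]$ and over $B_1$ are the same thing, and they form the Serre quotient of equivariant $B$-modules by the $\Delta$-power torsion ones. So $D^{H_1\times\Gm}(B_1)$ is the quotient of $D^{H\times\Gm}(B)$ by the thick subcategory generated by the cones of $\Delta$. Since $H_1$ is linearly reductive, an equivariant $B_1$-module which is projective over $B_1$ is a summand of $U\otimes B_1$ for some representation $U$ of $H\times\Gm$. Thus the perfect complexes over $B_1$ are generated by those over $B$. Consequently $\Sg^{H_1\times\Gm}(B_1)$ is the quotient of $\Sg^{H\times\Gm}(B)$ by the thick subcategory generated by the cones of $\Delta$, and $\Delta$ is nilpotent on every object of this subcategory.

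By Lemma \ref{colim}, the morphisms from $\Theta(M)$ to $\Theta(M')$ in this quotient are $\varinjlim_j\Hom(\Theta(M)(-j\delta),\Theta(M'))$. By Proposition \ref{orlov}, $\Theta(\cC)$ is a full subcategory stable under $(1)$, so the same colimit computes morphisms in $\cC/\cC_0$. The functor is therefore fully faithful.

By Lemma \ref{completion} the target is generated by equivariant $k[V_1]$-modules. These have finite resolutions by summands of modules $U\otimes k[V_1]$ with $U$ as above, and those lie in the image.
\end{proof}

\section{Equations}\label{sec_eq}

In this section we write $X_{\rhobar}$ as an equivariant complete intersection (Proposition \ref{presentation}) and deduce Corollary \ref{to_sg}.

The schemes of \cite{PQ} are defined over a finite field, and we extend scalars to $k$. They exist for every topologically finitely generated profinite group. We use the following facts from that paper.
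\begin{itemize}
\item The completed local rings of $X_{\rhobar}$ at points of $Y_{\rhobar}(k)$ are the framed deformation rings in characteristic $p$ (Lemma 5.17).
\item Every non-empty closed $\wG$-stable subset of $X_{\rhobar}$ contains $\rhobar$, because the ring of invariants is local and the orbit of $\rhobar$ is the only closed orbit in $Y_{\rhobar}$ (Section 6).
\item For $\Gamma_F$ these deformation rings are complete intersections of dimension $(d+1)\dim\wG$ (Theorem 1.1).
\end{itemize}

Let $k\br{x_1,\dots,x_r}/J$ be a minimal presentation of the completed local ring at $\rhobar$. By the last fact, obstruction theory and Tate duality give an isomorphism $V\cong J/(x_1,\dots,x_r)J$. The \emph{support variety} of $M\in\Coh(\fX_{\rhobar})$ consists of $0$ and of those $\xi\ne0$ for which the completion of $M$ is not perfect over $k\br{x_1,\dots,x_r}/(f_\xi)$, where $f_\xi\in J$ lifts $\xi$. It is independent of the choices \cite[Section 2]{AB}. This is the cone used in the introduction.

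From now on $\rhobar=\rho_\chi$, and $C$, $H$, $\wN$, $\fa$ are as in Section \ref{dual}. Let $F_{\rhobar}$ be the field cut out by $\rhobar$. It contains $\zeta_p$, so the maximal pro-$p$ quotient $\Pi$ of its absolute Galois group is a Demushkin group. The corresponding quotient of $\Gamma_F$ is $\Pi\rtimes C$. As $p\nmid|C|$, there is a $C$-equivariant minimal presentation
\[1\to\cR\to\cF\to\Pi\to1\]
with $\cF$ free pro-$p$; such presentations were applied to deformation rings by B\"ockle \cite{Bo}.

Since $\Pi$ has one relation and cohomological dimension $2$, the module $\overline\cR=\cR/\cR^p[\cR,\cR]$ is free of rank one over $\Fp\br\Pi$. The group $C$ acts on its coinvariants $H^2(\Pi,\Fp)^*$ through $\omega$. Projecting a generator to the $\omega$-eigenspace, we obtain a normal generator $r$ of $\cR$ on whose class in $\overline\cR$ the group $C$ acts through $\omega$.

Let $\widetilde X$ be the analogue of $X_{\rhobar}$ for the group $\cF\rtimes C$, with universal representation $\rho$. By \cite[Lemma 5.5, Proposition 8.3]{PQ}, $X_{\rhobar}$ is its closed subscheme $\rho(r)=1$. Deformations of $\cF\rtimes C$ are unobstructed, so $\widetilde X$ is regular at $\rhobar$, and hence everywhere. The scheme $\Hom(C,\wG)$ is a disjoint union of orbits and $\widetilde X$ is connected. Therefore
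\[\widetilde X=\wG\times^H\Spec P,\qquad X_{\rhobar}=\wG\times^H\Spec A,\]
where $\Spec P$ and $\Spec A$ are the loci on which $\rho|_C=\rhobar|_C$, and $P$ is regular. Let $x\in\Spec A$ be the point $\rhobar$, with ideal $\mm\subset P$. It lies in every non-empty closed $H$-stable subset of $\Spec P$. With $\mathbf H=H^1(\Pi,k)$, the tangent space of $P$ at $x$ is $(\mathbf H\otimes\wg)^C=H^1(\Gamma_F,\wg)$. We define an $H$-equivariant map
\[f:V\to P,\qquad f(\xi)=\xi\bigl(\ell(\rho(r))\bigr).\]

\begin{prop}\label{presentation}
The following hold:
\begin{enumerate}
\item the Koszul complex of $f$ resolves $A$, and $f(\xi)$ is a lift $f_\xi$ as above, up to a non-zero scalar;
\item $f(\xi)\in\mm^2$, and its Hessian on $(\mathbf H\otimes\wg)^C$ is, up to sign, the tensor product of the cup product on $\mathbf H$ with the form $\xi([\ ,\ ])$ on $\wg$;
\item if $\xi$ is regular and $y\neq x$ is a $k$-point of $\Spec A$ in $Y_{\rhobar}$, then $f(\xi)$ has non-zero differential at $y$.
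\end{enumerate}
\end{prop}
\begin{proof}
Write $A=P/J$. Over $P/\mm J$ the restriction of $\rho$ to $\cR$ is a $C$-equivariant homomorphism $\overline\cR\to\wg\otimes J/\mm J$. Let $X$ be the image of $r$. Its coordinates span $J/\mm J$, it lies in the $\omega$-eigenspace, and $V$ is the dual of the $\omega$-eigenspace of $\wg$. Since $f(\xi)\equiv\xi(X)$, the space $f(V)$ generates $J$ at $x$. Evaluation at $r$ identifies $H^2(\Gamma_F,\wg)$ with this eigenspace, and $X$ is the obstruction class. This gives the second half of (1).

Let $h^i=\dim H^i(\Gamma_F,\wg)$. By the dimension of the deformation ring and the Euler characteristic formula,
\[\dim A_x=(d+1)\dim\wG-\dim\wG/H=d\dim\wG+h^0=h^1-h^2=\dim P_x-\dim V.\]
So a basis of $V$ maps to a regular sequence in $P_x$. The supports of $J/(f(V))$ and of the higher Koszul homology are closed, $H$-stable and miss $x$. They are thus empty, which proves (1).

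Let $(\gamma_i)$ be a basis of $\cF$. Modulo $p$-th powers and triple commutators, $r$ equals $\prod_{i<j}[\gamma_i,\gamma_j]^{a_{ij}}$, where $(a_{ij})$ is, up to sign, the matrix of the cup product \cite[Proposition 3.9.13]{NSW}. As $p\ge3$, the omitted factors are trivial modulo $\mm^3$. So the quadratic term of $f(\xi)$ is $c\mapsto\sum_{i<j}a_{ij}\xi([c(\gamma_i),c(\gamma_j)])$, which is (2).

For (3) let $\Pi$ act on $\wg$ through $\rho_y$. The tangent space of $P$ at $y$ is $Z^1(\cF,\wg)^C$, and the differential of $f(\xi)$ is $c\mapsto\xi(c(r))$. By the choice of $r$ this linear form on $Z^1(\cF,\wg)$ is $C$-invariant. If it vanishes on the invariants, it therefore vanishes identically. Evaluation at $r$ gives an exact sequence
\[Z^1(\cF,\wg)\to\Hom_\Pi(\overline\cR,\wg)=\wg\to H^2(\Pi,\wg)\to0.\]
The image of the first map dies in the coinvariants $\wg_\Pi$, since $r$ lies in the Frattini subgroup of $\cF$. By duality $\dim H^2(\Pi,\wg)=\dim\wg_\Pi$, so the image is the whole kernel of $\wg\to\wg_\Pi$. If the differential is zero, it follows that the $p$-group $\rho_y(\Pi)$ fixes $\xi$. It then lies in a torus, so it is trivial and $y=x$.
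\end{proof}

Let $O=k[\fa^{\reg}]$, let $\cW\in P\otimes O$ be the function $f(\xi)$, and let $B_1=(P\otimes O)/(\cW)$.

\begin{cor}\label{to_sg}
The functor $M\mapsto M\otimes O$ induces $\Coh(\fX_{\rhobar})^{\reg}\cong\Sg_\mm^{\wN\times\Gm}(B_1)$.
\end{cor}
\begin{proof}
The category $\Coh(\fX_{\rhobar})$ is the subcategory $\cC\subset D^H(A)$ of complexes supported on $Y_{\rhobar}$. By Proposition \ref{presentation} (3), $B_1$ is regular at the points over $Y_{\rhobar}\setminus\{x\}$. So Proposition \ref{localise} applies, by Proposition \ref{parameters} (1) and (3). By Remark \ref{fibre}, $\cC_0$ consists of the irregular objects.
\end{proof}

\section{Reduction to the torus}\label{sec_normal}

We now separate the variables in $\cW$. The result is Theorem \ref{galois}, the Galois counterpart of Corollary \ref{aut_blocks}.

\subsection{The toral locus}
The formal neighbourhood of $x$ in the locus $\rho(\cF)\subset\wT$ is the formal spectrum of $\widetilde\Lambda=k\br{\widetilde S_p}$, where $\widetilde S_p=(X_*(T)\otimes\cF^{\mathrm{ab}})_C$ is a free $\Zp$-module. Class field theory and the norm from $F_{\rhobar}$ to $F$ identify its quotient $(X_*(T)\otimes\Pi^{\mathrm{ab}})_C$ with $S_p$. The representation over $\Lambda$ obtained from $\rho$ is the parameter of the universal deformation of $\chi$. The group $\wN$ acts on $\widetilde\Lambda$ and $\Lambda$ through $\Omega_\chi$. Let $f_S:\fa\to\widetilde\Lambda$ be the restriction of $f$.

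\begin{lem}\label{toral}
The Koszul complex of $f_S$ resolves $\Lambda$. A bounded complex of finite length $\Lambda$-modules is irregular, in the sense of Section \ref{sec_blocks}, if and only if it is perfect over $\widetilde\Lambda/(f_S(\xi))$ for all $\xi\in\fa^{\reg}$.
\end{lem}
\begin{proof}
The kernel of $\widetilde S_p\to S_p$ is $\mathcal K=(X_*(T)\otimes\Zp r)_C$. The elements $[a]-1$, with $a$ in a basis of $\mathcal K$, form a regular sequence generating the kernel $J_S$ of $\widetilde\Lambda\to\Lambda$. The map $\eta\mapsto\eta\otimes r$ identifies $\fa$ with $\mathcal K\otimes k=J_S\otimes_{\widetilde\Lambda}k$. Since $\eta(\rho(r))=[\eta\otimes r]$ and $d_1\ell=\mathrm{id}$, the map $f_S$ induces this same identification. This proves the first assertion.

The space $\Hom(\mathcal K,k)$ of cohomological operators of $\Lambda$ embeds into $\Ext^2_\Lambda(k,k)=H^2(S_p,k)$ by transgression, and its image is spanned by the classes of abelian extensions. Division by $p$ identifies $\mathcal K/p\mathcal K$ with $E_S$. The element $r/p\in\cF^{\mathrm{ab}}$ maps to an element of order $p$ in $\Pi^{\mathrm{ab}}$, that is, to a primitive $p$-th root of unity $\zeta$. So $\eta\otimes r$ corresponds to $\eta(\zeta)^{|C|}\in E_S$. Up to a non-zero scalar, the linear form $\alpha$ on $\fa$ thus corresponds to $\beta(\alpha)$, and $\Delta|_\fa$ corresponds to $\Delta_S$.

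By \cite[Theorem 2.5]{AB}, a point $\xi\neq0$ lies in the support of $\Ext^*_\Lambda(k,M)=H^*(S_p,M)$ over the ring of operators if and only if $\Ext^*(k,M)$ is unbounded over $\widetilde\Lambda/(f_S(\xi))$. As this ring is Gorenstein, that means that $M$ is not perfect over it. The second assertion follows.
\end{proof}

\subsection{The transverse directions}
Let $Z=(\mathbf H\otimes\fr)^C$. For $\xi\in\fa$ let $q_\xi$ be the quadratic term of $f(\xi)$ on $Z$.

\begin{lem}\label{lagrangian}
For $\xi\in\fa^{\reg}$ the form $q_\xi$ is non-degenerate. There is an $\wN$-stable decomposition $Z=L\oplus L'$ with $L$ and $L'$ isotropic for every $q_\xi$. In case {\rm(A)} we may arrange that the weight $\alpha^\vee$ has multiplicity $d/2$ in both $L$ and $L'$ whenever $\chi\circ\alpha^\vee\ne1$.
\end{lem}
\begin{proof}
The cup product is a perfect alternating form on $\mathbf H$, which $C$ scales by $\omega^{-1}$. For regular $\xi$ the form $\xi([\ ,\ ])$ is perfect on $\fr$, and $C$ scales it by $\omega$. Their tensor product is therefore perfect on $C$-invariants.

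It suffices to write $\mathbf H=\mathbf L\oplus\mathbf L'$ with $\mathbf L$, $\mathbf L'$ isotropic and $C$-stable, and to put $L=(\mathbf L\otimes\fr)^C$, $L'=(\mathbf L'\otimes\fr)^C$. Indeed, $\wN$ acts only on the factor $\fr$. By local class field theory $\mathbf H\cong k\oplus k(\omega^{-1})\oplus k[C]^d$. The form pairs the multiplicity spaces of the irreducible representations $\tau$ and $\tau'=\tau^*\otimes\omega^{-1}$.

If $\tau'\not\cong\tau$, we split the first multiplicity space arbitrarily and take annihilators in the second. In case (A) the degree $d$ is divisible by $p-1$, and we split into equal halves. If $\tau'\cong\tau$, the multiplicity space carries a perfect form. This form is alternating, unless the form on $\tau$ is alternating. In that case it is symmetric, and the multiplicity $d\dim\tau$ is even. Either way the multiplicity space is a sum of two isotropic halves.
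\end{proof}

Let $(P\otimes O)^\wedge$ be the graded $\mm$-adic completion for the group $\wN\times\Gm$. Let $\cW_S\in\widetilde\Lambda\otimes O$ be the function $f_S(\xi)$.

\begin{prop}\label{morse}
There is an $\wN\times\Gm$-equivariant isomorphism of $O$-algebras
\[(P\otimes O)^\wedge\cong(\widetilde\Lambda\otimes k[Z]\otimes O)^\wedge\]
under which $\cW=\cW_S+q_\xi$, and under which setting the coordinates of $Z$ to zero is restriction to the toral locus.
\end{prop}
\begin{proof}
Consider the functions $\eta(\ell(\rho(\gamma)))\in\mm$ with $\gamma\in\cF$. The differentials of those with $\eta\in\wt^*$ span the dual of $(\mathbf H\otimes\wt)^C$, and the differentials of those with $\eta\in\fr^*$ span $Z^*$. In the two spans we choose $\wN$-stable subspaces mapping isomorphically onto these duals, with bases $t$ and $z$. Then $(t,z)$ is a system of formal coordinates at $x$. By equivariance $\ell(\wT)\subset\wt$, so $z=0$ is the toral locus and $\widetilde\Lambda=k\br t$.

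Along the toral locus, tangent vectors of $\Spec P$ are $C$-invariant cocycles of $\cF$. They split into those with values in $\wt$ and those with values in $\fr$. At a point of $\wT$ the differential of $\ell$ is $\wT$-equivariant, so it preserves $\wt$ and $\fr$. Hence cocycles of the first kind kill $z$, and cocycles of the second kind kill $t$ and all $f(\xi)$ with $\xi\in\fa$. The latter cocycles are thus spanned by the $\partial/\partial z_i$, and $\partial\cW/\partial z_i$ vanishes on $z=0$.

It follows that $\cW=\cW_S(t,\xi)+\sum h_{ij}z_iz_j$ for a symmetric matrix $h$ over $(P\otimes O)^\wedge$. By linear reductivity we may choose $h$ equivariantly. Modulo $\mm$ it is the matrix $q$ of $q_\xi$, which is invertible over $O$. As $p$ is odd, the binomial series defines $g=(q^{-1}h)^{1/2}$. This matrix is self-adjoint for $q$, so $g^{\mathsf T}qg=qg^2=h$. The substitution $z\mapsto gz$ is equivariant and gives the result.
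\end{proof}

The next lemma is the basic step of Kn\"orrer periodicity.

\begin{lem}\label{swap}
Let $R_0$ be a regular ring, let $\cW_0\in R_0$ and $c\in R_0^\times$, and let $M$ be a bounded complex of finitely generated $R_0/(\cW_0)$-modules. In the singularity category of $R_0[u,v]/(\cW_0+cuv)$ there is a natural isomorphism $M[v]\cong(u\cdot M[u])[1]$, compatible with any grading for which the data are homogeneous.
\end{lem}
\begin{proof}
The middle term of $0\to u\cdot M[u]\to M[u,v]/(uv)\to M[v]\to0$ is the derived base change of $M$ from $R_0$, so it is perfect.
\end{proof}

\begin{thm}\label{galois}
There is an equivalence $\Coh(\fX_{\rhobar})^{\reg}\cong\bigoplus_{\lambda\in\Xi/\Omega_\chi}\cT(\Omega_{\chi,\lambda})$. The centre of $\wG$ acts on the summand $\lambda$ through $\lambda$, and $R^{\ps}$ acts through $R^{\ps}\to\Lambda^{\Omega_\chi}$.
\end{thm}
\begin{proof}
Let $(u_i)$ be a basis of the linear forms on $Z$ which vanish on $L$. By Lemma \ref{lagrangian} we have $q_\xi=\sum u_iv_i$, where the $v_i$ have weight $1$ and form an $O$-basis of $L^*\otimes O$. Put
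\[P'=\widetilde\Lambda[u],\qquad V'=\fa\oplus\textstyle\bigoplus_iku_i,\]
and let $f':V'\to P'$ be $f_S$ on the first summand and the inclusion on the second. By Lemma \ref{toral} its Koszul complex resolves $\Lambda$. The $v_i$ are the coordinates on the second summand, so the generic hypersurface of $f'$, with $\Delta|_\fa$ inverted, is
\[B_1'=(\widetilde\Lambda\otimes k[Z]\otimes O)/(\cW_S+q_\xi).\]
Its singular locus lies in $u=v=0$. We apply Proposition \ref{localise} with $H=H_1=\wN$ and with $\cC$ the complexes of finite length $\Lambda$-modules. By Remark \ref{fibre} and Lemma \ref{toral}, $\cC_0$ consists of the irregular complexes. Let $I$ be the ideal $(t,u,v)$. We obtain equivalences
\begin{equation}\label{chain}
(\cC/\cC_0)^\natural\cong\Sg_I^{\wN\times\Gm}(B_1')\cong\Sg_\mm^{\wN\times\Gm}(B_1)\cong\Coh(\fX_{\rhobar})^{\reg}.
\end{equation}
The first sends $M$ to $M\otimes k[L]\otimes O$. The second comes from Proposition \ref{morse} and Lemma \ref{completion}, and the third is Corollary \ref{to_sg}.

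The torus $\wT^\varphi$ acts trivially on $\Lambda$, so an $\wN$-equivariant $\Lambda$-module is graded by $\Xi$. By Proposition \ref{parameters} (3) we may extend each $\lambda$ to a character $\widetilde\lambda$ of its stabiliser, taking the trivial extension for $\lambda=0$. Then $M\mapsto\Ind(\widetilde\lambda\otimes M)$ identifies $\Lambda\rtimes\Omega_{\chi,\lambda}$-modules with the equivariant modules whose weights lie in $\Omega_\chi\lambda$. This decomposes $(\cC/\cC_0)^\natural$ as claimed. The centre of $\wG$ acts trivially on all the rings, so \eqref{chain} preserves central characters.

The functor of Corollary \ref{to_sg} is linear over $P^H$, and an element of $R^{\ps}$ acts through an element of $P^H$. That element differs from its restriction to the toral locus by an element of the ideal $(u,v)$. The $u_i$ kill $M\otimes k[L]\otimes O$. By Lemma \ref{swap} the $v_i$ also act on it by zero in the non-equivariant singularity category. Equivariant morphisms embed into non-equivariant ones, by the proof of Lemma \ref{completion}. This proves the last assertion.
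\end{proof}

\section{The correspondence}\label{sec_main}

We can now compare the two sides.

\begin{thm}\label{main}
There is an equivalence $\mathfrak A_\chi$ with properties {\rm(1)} and {\rm(2)} of Theorem \ref{intro_main}.
\end{thm}
\begin{proof}
Compose the equivalences of Corollary \ref{aut_blocks} and Theorem \ref{galois}. Property (2) is part of that theorem, and property (1) follows from it and Proposition \ref{tori} (1).
\end{proof}

\begin{remar}
In case (B) the same proof works if $\chi\mapsto\rho_\chi$ is precomposed with the twist by an $\Omega$-invariant character of $S(F)$. The theorem does not single out one of these normalisations.
\end{remar}

\subsection{Parabolic induction}
Assume (A), and that $\chi\circ\alpha^\vee\ne1$ for all $\alpha\in\Phi$. Then $H^0=\wT$, $H=\wN$ and $V=\fa$. Let $\mathbf B\supset T$ and $\widehat{\mathbf B}\supset\wT$ be the Borel subgroups for a system of positive roots $\Phi^+$. The stack of $\widehat{\mathbf B}$-valued representations whose toral part deforms $\rho_\chi$ is $[\Spec A^+/\wT]$, where $\Spec A^+\subset\Spec A$ is the locus on which $\rho$ takes values in $\widehat{\mathbf B}$. It is formally smooth over the deformation space of $\chi$, as $H^2(\Gamma_F,\fr)=0$.

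For a complex $M$ of finite length $\Lambda$-modules let $M^+$ be its pullback to $\Spec A^+$. The normalised Eisenstein functor is the pushforward
\[\mathrm{Eis}(M)=\Ind_{\wT}^H(M^+\otimes\nu^{-1})\bigl[\tfrac d2|\Phi^+|\bigr],\qquad\nu=\tfrac d2\sum_{\alpha\in\Phi^+}\alpha^\vee\in X^*(\wT).\]

\begin{prop}\label{eis}
The complex $\Ind_{\mathbf B(F)}^{G(F)}(\chi\otimes M)$ lies in $D(G(F))^{\reg}_\chi$, and $\mathfrak A_\chi$ takes it to $\mathrm{Eis}(M)$, naturally in $M$.
\end{prop}
\begin{proof}
Let $N=N_G(T)(F)$. Restriction of functions is a surjection
\[\Ind_{\mathbf B(F)}^{G(F)}(\chi\otimes M)\to\Ind_{T(F)}^N(\chi\otimes M).\]
Its kernel consists of compactly supported sections over the set of Borel subgroups not containing $T$. A Borel subgroup which contains a regular subgroup of $T(F)$ contains $T$. So the kernel is irregular for $N$, by Lemma \ref{stalk}. By Theorem \ref{restriction} the parabolic induction lies in the block. In \eqref{chain} it corresponds to $\Ind_{\wT}^{\wN}M$, and so to $\Ind_{\wT}^{\wN}(M\otimes k[L]\otimes O)$.

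Grade all rings by a regular dominant cocharacter of $\wT$. The subgroup $\widehat{\mathbf B}\subset\wG$ is cut out by the functions of positive degree, and its projection to $\wT$ is given by the degree zero part of its coordinate ring. The same is then true of $A^+$ modulo any power of $\mm$. In the coordinates of Proposition \ref{morse} the completion of $M^+\otimes O$ is therefore that of $M\otimes k[Z^+]\otimes O$, where $Z^+\subset Z$ is the sum of the weight spaces for the $\alpha^\vee$ with $\alpha\in\Phi^+$.

Choose dual bases of the weight spaces for $\pm\alpha^\vee$, adapted to $L\oplus L'$. One passes from $L$ to $Z^+$ by replacing, for each $\alpha\in\Phi^+$, exactly $d/2$ basis vectors of weight $-\alpha^\vee$ by their partners of weight $\alpha^\vee$. The coordinate of such a partner has weight $-\alpha^\vee$. So by Lemma \ref{swap} each replacement twists by $\alpha^\vee$ and shifts by $[-1]$. Hence
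\[M\otimes k[Z^+]\otimes O\cong(M\otimes k[L]\otimes O)\otimes\nu\,\bigl[-\tfrac d2|\Phi^+|\bigr]\]
in the $\wT\times\Gm$-equivariant singularity category. Inducing to $\wN$ gives the assertion.
\end{proof}

\subsection{The stable category}

\begin{cor}\label{stable}
Let $G=\GL_n$ with $n=e>1$. Then Corollary \ref{intro_stable} holds, and for every $i$ both categories in it are equivalent to $\cT(\Omega_\chi)$. Representations induced from proper parabolic subgroups of $G_{b_i}(F)$ are irregular.
\end{cor}
\begin{proof}
An element of $V$ is conjugate to its multiples by $\mu_e$, so its characteristic polynomial has the form $X^e-c$. It is thus either nilpotent or regular. So an object of $\Coh(\fX_{\rhobar})$ is irregular exactly when its support variety is nilpotent.

A non-trivial elementary subgroup $E\subset G_b(F)$ acts on the isocrystal through a non-trivial character, and hence through its $e=n$ Galois conjugates. So $E$ has order $p$, is regular, and generates a copy of the field $F'$. Inverting $\Delta_E$ then gives Tate cohomology. The group $E$ lies in no proper parabolic subgroup, which by Lemma \ref{stalk} gives the last assertion.

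Finally $\Xi=\ZZ$ with trivial action of $\Omega$. The isocrystal attached to $i\in\Xi$ has rank one over $F'$, so it is isoclinic and equals $b_i$. The rest follows from Theorem \ref{main} and Corollary \ref{aut_blocks}.
\end{proof}

In particular, the stable blocks of $\GL_e(F)$ are equivalent to those of the units of a central division algebra of dimension $e^2$ over $F$. This is a Jacquet--Langlands correspondence in characteristic $p$ which preserves the parameter $\rhobar$.

\end{document}
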